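\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hyp}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\diam}{diam}

\title{The Mean-Field Limit for the Vlasov-Poisson System for Ions:\\
Validity for Cut-off $N^{-1/2+\e}$ and Failure for Cut-off $N^{-1-\e}$}
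\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ ions on the three-dimensional torus, smeared at scale $N^{-\beta}$ and coupled to thermalized electrons. Griffin-Pickering showed that their dynamics converge to the Vlasov-Poisson system for ions if $\beta<1/3$. For the electron Vlasov-Poisson system the best available range, due to Feistl-Held and Pickl, is $\beta<5/12$.

We prove the mean-field limit for both systems for every $\beta<1/2$, on arbitrary time intervals and without differentiability assumptions on the initial density. The average distance between microscopic and mean-field trajectories is at most $N^{-1/2+\e}$, and the maximal distance is at most $N^{-1/4}$. The proof gives each particle its own error tolerance, determined by the chains of slow encounters issuing from it, and rests on a law of large numbers for the particles of large tolerance.

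We also show that the cut-off cannot be removed from the ion model. If $\beta>1$, the electrons screen each ion completely and the limit is free transport. The range $1/2\le\beta\le1$ remains open.
\end{abstract}

\section{Introduction}

Ions in a collisionless plasma whose electrons are in thermal equilibrium are modelled by the system
\begin{equation}\label{eq:vpme}
\partial_t f+v\cdot\nabla_x f-\nabla\Phi\cdot\nabla_v f=0,\qquad
-\Delta\Phi=\rho_f-e^{\Phi},\qquad \rho_f=\int_{\R^3}f\dd v,\qquad f|_{t=0}=f_0 .
\end{equation}
Here $f_0$ is a probability density on $\TT^3\times\R^3$, and $e^\Phi$ is the density of the electrons. Global well-posedness was established in \cite{GPIWP}. This article asks how small the ions of a microscopic model may be if \eqref{eq:vpme} is to describe them as their number $N$ tends to infinity.

\paragraph{The Mean-Field Limit for Vlasov-Poisson Systems.}
For Lipschitz forces the limit is classical \cite{BH,Dob}. Singular forces weaker than the three-dimensional Coulomb force are treated without cut-off in \cite{HJ,BDJ}, and Duerinckx and Jabin \cite{DJ} recently reached the two-dimensional Coulomb force. The three-dimensional results of \cite{FW,NN} require noise in the particle dynamics.

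For deterministic Coulomb dynamics in three dimensions, with general velocity distributions, the known derivations cut off the force at a scale $N^{-\beta}$. Building on Boers and Pickl \cite{BP}, Lazarovici and Pickl \cite{LP} obtained $\beta<1/3$. This was improved to $\beta<7/18$ by Grass \cite{Grass} and to $\beta<5/12$ by Feistl-Held and Pickl \cite{FHP}.

In the ion model the force depends nonlinearly on the particles. Griffin-Pickering and Iacobelli \cite{GPI} obtained $\beta<1/15$, and Griffin-Pickering \cite{GP} obtained $\beta<1/3$. The latter paper names the derivation from point ions as an open problem.

\paragraph{The Method.}
As in \cite{BP,LP,GP}, we compare the particles with independent particles following the mean-field flow. From \cite{HJ,Grass,FHP} we take the idea of integrating the force over an encounter. From \cite{Grass,FHP} we take the idea of allowing larger errors to particles that have a close encounter at low relative speed. Those papers use two and three classes of particles respectively, and \cite{FHP} suggests that a finer subdivision should give more. We add four ingredients.
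\begin{enumerate}[(i)]
\item A particle with a large error may hit particles that its mean-field trajectory misses. We follow this effect along chains of encounters, and prove that the affected particles are sparse near every trajectory.
\item On short time intervals the error of a particle is almost constant. This bounds the number of its encounters at distances far below that error.
\item Particles that travel together form small clusters, which we control by their energy.
\item A maximum principle controls the electrons through the potential of the ions alone. The estimate used in \cite{GP} needs a bound on the mollified empirical density, which is unbounded when $\beta>1/3$.
\end{enumerate}

\subsection{Main Results}

\subsubsection{Particle and Mean-Field Dynamics}

We use the model of \cite{GP}. Fix a smooth, radial, non-negative $\chi$ of integral one, supported in the closed unit ball. For $r\le1/4$ let $\chi_r=r^{-3}\chi(\cdot/r)$, regarded as a function on $\TT^3$. For a probability measure $\mu$, let $\Phi_r[\mu]$ be the unique solution, which is smooth, of
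\[
-\Delta\Phi_r[\mu]=\chi_r*\mu-e^{\Phi_r[\mu]} .
\]
The particle system is
\begin{equation}\label{eq:particles}
\dot X_i=V_i,\qquad \dot V_i=-\nabla\Phi_r[\mu_X](X_i),\qquad \mu_X=\frac1N\sum_{j=1}^N\delta_{X_j}.
\end{equation}
Its initial data $z_i=(x_i,v_i)$ are independent with law $f_0$.

Let $f_r$ solve \eqref{eq:vpme} with $\Phi$ replaced by $\Phi_r[\rho_{f_r}]$, and let $(Y,W)(t,z)$ be its characteristic flow. Both regularised problems are globally well-posed \cite{GP,GPIWP}. The \emph{mean-field particles} $(Y_i,W_i)(t)=(Y,W)(t,z_i)$ are independent with law $f_r(t)$. For a given $T>0$ we set
\[
\Delta_i=\sup_{0\le t\le T}\big(|X_i-Y_i|+|V_i-W_i|\big).
\]

\begin{hyp}\label{hyp}
$f_0\in L^\infty$, and $\|\rho_{f_r}(t)\|_{L^\infty}\le D$ for all $t\le T$ and $r\le1/4$.
\end{hyp}

We quote two facts from \cite{GP}. Suppose that
\begin{equation}\label{eq:f0}
(1+|v|^k)f_0\in L^1\cap L^\infty\quad\text{for some }k>3 .
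\end{equation}
Then Assumption \ref{hyp} holds for every $T$. Moreover, as $r\to0$, the flow $(Y,W)$ converges uniformly on $[0,T]\times\TT^3\times\R^3$ to the flow of the unique solution $f$ of \eqref{eq:vpme} whose density is bounded locally in time.

\subsubsection{Validity and Failure of the Limit}

\begin{thm}\label{thm:main}
Let Assumption \ref{hyp} hold, and let $0<\e\le1/12$ and $A>0$. There is a constant $C$ such that, for all $N$ and all $r\in[N^{-1/2+\e},1/4]$, with probability at least $1-CN^{-A}$,
\[
\max_i\Delta_i\le N^{-1/4}\qquad\text{and}\qquad \frac1N\sum_{i=1}^N\Delta_i\le N^{-1/2+\e}.
\]
\end{thm}

The proof also improves the known range for pair interactions.

\begin{thm}\label{thm:pair}
On $\TT^3$ or $\R^3$, let $K_r=-\nabla G_r$, where $G_r\in C^{1,1}$ is even and satisfies
\begin{equation}\label{eq:kernel}
|\nabla^mG_r(x)|\le C(|x|+r)^{-1-m},\qquad m=0,1,2 .
\end{equation}
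Replace the force in \eqref{eq:particles} by $K_r*\mu_X$, and the mean-field force by $K_r*\rho_{f_r}$. Then Theorem \ref{thm:main} remains true.
\end{thm}

This includes the electrostatic and gravitational forces with the cut-off used in \cite{FHP}. The next result is specific to ions.

\begin{thm}\label{thm:fail}
Assume \eqref{eq:f0}, fix $T>0$, and let $r=r(N)\le1/4$ satisfy $Nr\log^2(1/r)\to0$. For large $N$, with probability at least $1-CN^2r^2$, the solution of \eqref{eq:particles} satisfies
\[
\max_i\sup_{0\le t\le T}\big(|X_i-x_i-tv_i|+|V_i-v_i|\big)\le Cr^2 .
\]
\end{thm}

\begin{cor}\label{cor}
Assume \eqref{eq:f0} and let $r=N^{-\beta}$. For each $t\ge0$, the empirical measure of $(X_i,V_i)(t)$ converges weakly, in probability,
\begin{enumerate}[(i)]
\item to the solution $f(t)$ of \eqref{eq:vpme}, if $0<\beta<1/2$;
\item to $f_0(x-tv,v)$, if $\beta>1$.
\end{enumerate}
If $\rho_{f_0}\not\equiv1$, the limit in (ii) does not solve \eqref{eq:vpme} on any interval $[0,T]$.
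\end{cor}

\begin{remark}
For $r=0$ the model is not even defined: in three dimensions, $-\Delta\Phi+e^\Phi=\mu$ has no solution if $\mu$ has a positive atom (see \cite{BMP,BLOP}). Theorem \ref{thm:fail} is a dynamical counterpart of this known fact. Its proof uses that the force in \eqref{eq:particles} is evaluated at the centre of the ion.
\end{remark}

\begin{remark}
We do not settle the range $1/2\le\beta\le1$. At $\beta=1/2$ the cut-off reaches the central limit scale, and we expect that the mean-field particles then cease to predict which ions come within distance $r$. Also, \cite{GP} proves more than Theorem \ref{thm:main} in some respects when $\beta<1/3$. It gives $\max_i\Delta_i\le r$ outside an event of stretched exponentially small probability, does not need $f_0\in L^\infty$, and has versions in all dimensions $d\geq2$.
\end{remark}

\subsection{Structure of the Paper}

Section \ref{sec:pot} treats the potential and the mean-field flow. Section \ref{sec:lln} constructs the tolerances and proves the laws of large numbers. Theorems \ref{thm:main} and \ref{thm:pair} are proved in Section \ref{sec:mfl}. Theorem \ref{thm:fail} and Corollary \ref{cor} are proved in Section \ref{sec:fail}.

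\paragraph{Notation.}
On $\TT^3$, $|x|$ is the distance to $0$. On phase space we use $|z-z'|=|x-x'|+|v-v'|$. In Sections \ref{sec:pot}--\ref{sec:mfl}, Assumption \ref{hyp} holds, $N$ is large, and
\begin{gather*}
\ell=N^{-1/2+\e}\le r,\qquad \kappa=N^{-1/4},\qquad Q=\exp\big((\log N)^{2/3}\big),\qquad M=\lceil\log\log N\rceil,\\
\cD=\{\ell,2\ell,4\ell,\dots\}\cap(0,2].
\end{gather*}
Constants may depend on $\e,T,D,\|f_0\|_\infty$ and $\chi$. We write $a\prec b$ if $a\le N^{o(1)}b$, where $o(1)$ is deterministic and uniform in all other parameters. For instance, $Q^{6M}\prec1$.

An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(N^{-A})$ for every $A$, uniformly in all parameters. We freely intersect polynomially many such events. If an estimate holds w.h.p.\ for each $t$, then by Fubini's theorem and Markov's inequality it holds w.h.p.\ for all $t\in[0,T]$ outside a set of measure $N^{-3}$. We call the excluded times \emph{exceptional}.

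\section{Analysis of the Potential}\label{sec:pot}

Let $G$ be the even, mean-zero solution of $-\Delta G=\delta_0-1$ on $\TT^3$. Put $K=-\nabla G\in L^1$, $G_r=G*\chi_r$ and $K_r=-\nabla G_r$. The standard bounds \eqref{eq:kernel} hold, and they remain true with $\ell$ in place of $r$ on the right. We have $K_r(0)=0$ and
\[
-\nabla\Phi_r[\mu]=K_r*\mu-K*e^{\Phi_r[\mu]} .
\]
We abbreviate $\rho=\rho_{f_r}$, $\Phi^f=\Phi_r[\rho]$ and $E^f=-\nabla\Phi^f$.

\begin{lemma}\label{lem:pb}
Let $-\Delta\Phi_m=\rho_m-e^{\Phi_m}$ for smooth probability densities $\rho_1,\rho_2$. Then $e^{\Phi_m}\le\|\rho_m\|_\infty$, and
\[
\|\Phi_1-\Phi_2\|_\infty\le2\|G*(\rho_1-\rho_2)\|_\infty .
\]
\end{lemma}

\begin{proof}
For the first claim, evaluate the equation at a maximum of $\Phi_m$. For the second, let $h=G*(\rho_1-\rho_2)$ and $\psi=\Phi_1-\Phi_2-h$, so that $\Delta\psi=e^{\Phi_1}-e^{\Phi_2}$. At a maximum of $\psi$ we have $\Phi_1\le\Phi_2$, whence $\max\psi\le\|h\|_\infty$. Thus $\Phi_1-\Phi_2\le2\|h\|_\infty$. Now exchange the indices.
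\end{proof}

\begin{lemma}\label{lem:flow}
The field $K*e^{\Phi^f}$ is $C$-Lipschitz. There is $L=\exp(C\sqrt{\log N})$ such that, for all $z,z'$, the difference $y=Y(\cdot,z)-Y(\cdot,z')$ satisfies
\begin{equation}\label{eq:bilip}
L^{-1}|z-z'|\le|y|+|\dot y|\le L|z-z'|,\qquad|\ddot y|\le L|y|\qquad\text{on }[0,T].
\end{equation}
Moreover, for all functions $h\ge0$ on $\TT^3$, all $\gamma>0$ and all $z$,
\begin{equation}\label{eq:dens}
\int h(Y(t,z'))f_0(z')\dd z'\le D\|h\|_1,\qquad
\int_{|z'-z|\le\gamma}h(Y(t,z'))f_0(z')\dd z'\prec\gamma^3\|h\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:pb}, $e^{\Phi^f}\le D$, so $|\nabla\Phi^f|\le2D\|K\|_1$. Hence $e^{\Phi^f}$ and $K*e^{\Phi^f}$ are $C$-Lipschitz. By \eqref{eq:kernel}, $E^f$ is therefore $C\log N$-Lipschitz. As in \cite{LP}, the logarithmic derivative of $\sqrt{\log N}\,|y|+|\dot y|$ is then bounded in absolute value by $C\sqrt{\log N}$. This gives \eqref{eq:bilip}.

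The first bound in \eqref{eq:dens} is Assumption \ref{hyp}. For the second, the flow preserves volume, and $|z'-z|\le\gamma$ confines $W(t,z')$ to a ball of radius $L\gamma$.
\end{proof}

Note that every fixed power of $L$ is smaller than $Q$ for large $N$.

\section{Laws of Large Numbers for Encounters}\label{sec:lln}

We use Bernstein's inequality \cite{BLM} in the following form. For at most $N$ independent copies $U_j$ of a variable $U$ with $|U|\le B$, w.h.p.
\begin{equation}\label{eq:bern}
\Big|\sum_j(U_j-\EE U)\Big|\le\sqrt{N\EE U^2}\,\log N+B\log^2N,\qquad
\sum_j|U_j|\le2N\EE|U|+2B\log^2N .
\end{equation}
The second bound follows from the first, applied to $|U|$.

\subsection{Two-Particle Encounters}

Let $b(z,z')=\min_{[0,T]}|Y(t,z)-Y(t,z')|$, and put
\[
b_{ij}=b(z_i,z_j),\qquad g_{ij}=|z_i-z_j| .
\]
By \eqref{eq:bilip}, $g_{ij}$ measures the relative speed during a close encounter. The next two lemmas are variants of estimates in \cite{Grass,FHP}.

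\begin{lemma}\label{lem:hit}
Fix $z$ and let $z'$ have law $f_0$. Then $\PP\big(|z-z'|\le\gamma,\ b(z,z')\le a\big)\prec\gamma^4a^2$ for all $a,\gamma>0$.
\end{lemma}

\begin{proof}
If $a\ge\gamma$, the probability is at most $C\gamma^6$. Let $a<\gamma$. On the event in question, the two trajectories stay within distance $2a$ for a time at least $\min\{T,a/(L\gamma)\}/2$. By \eqref{eq:dens}, the expectation of this time on $\{|z-z'|\le\gamma\}$ is $\prec\gamma^3a^3$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:pass}
Let $g=|z-z'|>0$ and $y=Y(\cdot,z)-Y(\cdot,z')$. Let $x$ be a Lipschitz curve on $[0,T]$ with $|x-y|\le g/(8L)$ and $|\dot x-\dot y|\le g/(8L)$. Put $\tau(a)=|\{t:|x(t)|\le a\}|$. Then
\[
\tau(a)\le\frac{Qa}{g\wedge1}\quad\text{for all }a>0,\qquad\qquad
\tau(a)\prec\frac aR\,\tau(R)\quad\text{if }a\le R\prec g\wedge1 .
\]
\end{lemma}

\begin{proof}
We show that $\tau(a)\le8L^5(a/R)\tau(R)$ for $a\le R\le g\wedge1$. Both claims follow from this, since $\tau$ is non-decreasing and at most $T$. We may assume $a\le R/L^3$. Divide $[0,T]$ into intervals of equal length $h\in[h_0/2,h_0]$, where $h_0=R/(L^4g)$.

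Suppose that one of them, $J$, contains a time $t_0$ with $|x(t_0)|\le a$. Since $|\dot x|\le2Lg$, we have $|x|\le3R/L^3\le R$ on $J$. Also $|y(t_0)|\le g/(4L)$, so $|\dot y(t_0)|\ge3g/(4L)$ by \eqref{eq:bilip}. On $J$ the vector $\dot y$ varies by at most $L^2gh_0\le g/(8L)$. Hence the component of $\dot x$ in the direction of $\dot y(t_0)$ is at least $g/(2L)$ on $J$. The time spent in $\{|x|\le a\}$ during $J$ is thus at most $4La/g\le8L^5(a/R)|J|$. Sum over such $J$.
\end{proof}

\subsection{Chains and Tolerances}

The error that we allow for an encounter between $i$ and $j$ is
\[
\lambda_{ij}=\frac{N^{-1/2}}{\max\{g_{ij},\kappa\}}\le\kappa .
\]

\begin{definition}
A sequence of distinct indices $(j_0,\dots,j_k)$, $k\ge1$, is a \emph{chain} with $k$ links if the numbers $\lambda_m=\lambda_{j_mj_{m+1}}$ satisfy, with the convention $\lambda_k=\lambda_{k-1}$,
\[
\ell<\lambda_0<\dots<\lambda_{k-1}\qquad\text{and}\qquad b_{j_mj_{m+1}}\le4\lambda_{m+1}\quad(0\le m<k).
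\]
Its \emph{level} is $\lambda_0$. The \emph{tolerance} $\delta_i\in[\ell,\kappa]$ is the largest level of a chain starting at $i$. If there is no such chain, we set $\delta_i=\ell$.
\end{definition}

\begin{lemma}\label{lem:closed}
If $i\ne j$ and $b_{ij}\le4\max\{\lambda_{ij},\delta_j\}$, then $\delta_i\ge\lambda_{ij}$.
\end{lemma}

\begin{proof}
We may assume $\lambda_{ij}>\ell$. If $b_{ij}\le4\lambda_{ij}$, then $(i,j)$ is a chain. Otherwise $\delta_j>\lambda_{ij}$, and there is a chain $(j_0,\dots,j_k)$ of level $\delta_j$ with $j_0=j$. If it avoids $i$, then $(i,j_0,\dots,j_k)$ is a chain of level $\lambda_{ij}$. If $i=j_m$ with $m<k$, then $(j_m,\dots,j_k)$ is a chain of level at least $\delta_j$. If $i=j_k$, the same is true of $(j_k,j_{k-1})$.
\end{proof}

\begin{lemma}\label{lem:chains}
Let $s\ge\ell$. Conditionally on $z_{j_0}$, the expected number of chains with $k$ links and level greater than $s$ that start at $j_0$ is at most $\big(N^{o(1)}/(Ns^2)\big)^k$, with $o(1)$ independent of $k$. In particular, w.h.p.\ no chain has more than $M$ links.
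\end{lemma}

\begin{proof}
Sort the chains by the conditions $\lambda_m\in(s_m,2s_m]$, where $s_m\in\{s,2s,4s,\dots\}$ and $s_k=s_{k-1}$. There are at most $(C\log N)^k$ possibilities. The $m$th link requires $g_{j_mj_{m+1}}\le N^{-1/2}/s_m$ and $b_{j_mj_{m+1}}\le8s_{m+1}$. We integrate successively over $z_{j_k},\dots,z_{j_1}$, using Lemma \ref{lem:hit}, and count $N$ choices for each index. Up to a factor $N^{o(1)}$ per link, we get
\[
\prod_{m=0}^{k-1}\frac{s_{m+1}^2}{Ns_m^4}=N^{-k}\,\frac{s_{k-1}^2}{s_0^2}\prod_{m=0}^{k-1}s_m^{-2}\le(Ns^2)^{-k}.
\]
The last claim follows because $N\ell^2=N^{2\e}$ and $M\to\infty$.
\end{proof}

Thus a particle has tolerance above $s$ with probability $\prec1/(Ns^2)$. These events are dependent, but they obey a local law of large numbers. We say that a function $\phi\ge0$ on phase space has \emph{type} $(B,H)$ if
\[
\phi\prec B,\qquad\int\phi f_0\prec H,\qquad\int_{|z'-z|\le\gamma}\phi f_0\prec\gamma^3H\quad\text{for all $z$ and $\gamma>0$}.
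\]
Such functions are supplied by \eqref{eq:dens}. The proof below uses a disjointness argument in the spirit of Erd\H os and Tetali \cite{ET}.

\begin{prop}\label{prop:sparse}
Let $s\in\cD$, and let $\phi$ have type $(B,H)$. Then w.h.p.
\[
\sum_{j:\,\delta_j>s}\phi(z_j)\prec B+\frac H{s^2}.
\]
The same holds for the sum over $j\ne i$ if $\phi$ also depends on $z_i$.
\end{prop}

\begin{proof}
It suffices to prove the second statement. We condition on $z_i$, and may assume $s\le\kappa$. Put $\gamma=MN^{-1/2}/s$. A chain of level greater than $s$ with at most $M$ links stays within distance $\gamma$ of its starting point in phase space. Since $N\gamma^3\prec s^{-2}$, we may apply \eqref{eq:bern} conditionally on $z_k$ to find a deterministic $B'\prec B+H/s^2$ such that w.h.p.
\begin{equation}\label{eq:local}
\sum_{j\ne i:\ |z_j-z_k|\le7\gamma}\phi(z_j)\le B'\qquad\text{for every }k .
\end{equation}
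The case $k=i$ accounts for all $j$ that start such a chain passing through $i$.

Tile phase space by boxes with sides between $\gamma$ and $2\gamma$. Colour them with a bounded number of colours, so that distinct boxes of one colour are more than $2\gamma$ apart. For a box $q$, let $S_q$ be the sum of $\phi(z_{j_0})$ over the chains that avoid $i$, have level greater than $s$ and at most $M$ links, and satisfy $z_{j_0}\in q$. By \eqref{eq:local} and Lemma \ref{lem:chains}, it remains to bound $\sum_q(S_q\wedge B')$ over the boxes of one colour. By Lemma \ref{lem:chains} again, $m:=\sum_q\EE S_q\prec H/s^2$.

Chains starting in distinct boxes of one colour share no index. Hence, when a product of distinct $S_q$ is expanded, only terms with disjoint index sets survive, and the expectations of these terms factorise. Using $2^{x\wedge1}\le1+x$ for $x\ge0$, we obtain
\[
\EE\,2^{\sum_q(S_q\wedge B')/B'}\le\EE\prod_q\Big(1+\frac{S_q}{B'}\Big)\le\prod_q\Big(1+\frac{\EE S_q}{B'}\Big)\le e^{m/B'} .
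\]
By Markov's inequality, $\sum_q(S_q\wedge B')\le2m+B'\log^2N$ w.h.p.
\end{proof}

Taking $\phi=1$ gives $\#\{j:\delta_j>s\}\prec s^{-2}$. Summing over $s\in\cD$, we find that w.h.p.
\begin{equation}\label{eq:mean}
\frac1N\sum_j\delta_j\le\ell+\frac{N^{o(1)}}{N\ell}\le2\ell .
\end{equation}

\subsection{Clusters}

Lemma \ref{lem:pass} applies only to pairs whose relative speed exceeds their errors. We group the other pairs into clusters.

\begin{lemma}\label{lem:clusters}
W.h.p.\ there are a partition of $\{1,\dots,N\}$ into \emph{clusters} of at most $M$ elements, and numbers $\omega_i$, with the following properties. Here $\cC_i$ is the cluster containing $i$, and $\diam\cC=\max_{j,k\in\cC}g_{jk}$.
\begin{enumerate}[(i)]
\item $\ell\le\omega_i\le\delta_i\prec\omega_i$.
\item If $j\notin\cC_i$, then $g_{ij}\ge Q\max\{\omega_i,\omega_j\}$ and $\kappa\prec g_{ij}$.
\item If $|\cC_i|\ge2$, then $\delta_i=\kappa$, $\omega_j=\omega_i$ for all $j\in\cC_i$, and $\diam\cC_i\le\omega_i/Q$.
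\end{enumerate}
\end{lemma}

\begin{proof}
The probability that some $M+1$ points $z_j$ have diameter at most $\kappa$ is at most $N(CN\kappa^6)^M$. We exclude this event. Let $\gamma_0=\kappa Q^{-6M}$. Consider the partitions whose blocks satisfy $|\cC|\le M$ and $\diam\cC\le\gamma_0Q^{3|\cC|}$; the partition into singletons is one of them. Choose one with the fewest blocks.

Two distinct blocks $\cC,\cC'$ are more than $\gamma_0Q^{3\max\{|\cC|,|\cC'|\}+2}$ apart. Otherwise their union would have diameter at most $\gamma_0Q^{3(|\cC|+|\cC'|)}\le\kappa$, hence at most $M$ elements, and we could merge them. Set
\[
\omega_i=\min\{\delta_i,\gamma_0Q^{3|\cC_i|+1}\}.
\]
Then (i) and (ii) hold. If $j\in\cC_i\setminus\{i\}$, then $b_{ij}\le g_{ij}\le\kappa=\lambda_{ij}$. Thus $\delta_i=\kappa$, and (iii) follows.
\end{proof}

\subsection{Law of Large Numbers for Perturbed Trajectories}

\begin{definition}
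A family of Lipschitz curves $X_i=Y_i+\xi_i$ on $[0,T]$ is \emph{admissible} if $|\xi_i|\le\omega_i$ and $|\dot\xi_i|\le\omega_i$ for all $i$. For such a family we put
\[
\tau_{ij}(a;I)=\big|\{t\in I:|X_i-X_j|\le a\}\big|,\qquad\tau_{ij}(a)=\tau_{ij}(a;[0,T]).
\]
\end{definition}

The family $(Y_i)$ is admissible. By Lemma \ref{lem:clusters}(ii), Lemma \ref{lem:pass} applies to $X_i-X_j$ whenever $j\notin\cC_i$. The purpose of the tolerances is the following bound.

\begin{lemma}\label{lem:single}
Let $(X_i)$ be admissible, $j\notin\cC_i$ and $a\ge\ell$. If $\tau_{ij}(a)>0$, then
\begin{equation}\label{eq:key}
\frac1{N(g_{ij}\wedge1)}\prec N^{-\e}\delta_i\,a .
\end{equation}
Consequently, for every $j\notin\cC_i$,
\begin{equation}\label{eq:single}
\frac1N\int_0^T(|X_i-X_j|+\ell)^{-2}\dd t\prec N^{-\e}\delta_i .
\end{equation}
\end{lemma}

\begin{proof}
We claim that $\lambda_{ij}\le\max\{\delta_i,a\}$. Suppose that $\lambda_{ij}>\delta_i$. Then $b_{ij}>4\max\{\lambda_{ij},\delta_j\}$ by Lemma \ref{lem:closed}. Hence $b_{ij}\le a+\delta_i+\delta_j\le a+b_{ij}/2$, and so $a\ge2\lambda_{ij}$, as claimed.

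Since $\kappa\prec g_{ij}$, we have $1/(Ng_{ij})\prec N^{-1/2}\lambda_{ij}$. The left side of \eqref{eq:key} is therefore $\prec N^{-1/2}\max\{\delta_i,a\}$. This is at most $N^{-\e}\delta_ia$, because $\delta_i,a\ge\ell$. For \eqref{eq:single}, combine \eqref{eq:key} with the first bound of Lemma \ref{lem:pass} and
\begin{equation}\label{eq:dyadic}
(|x|+\ell)^{-2}\le C\sum_{a\in\cD}a^{-2}\one_{|x|\le a}.\qedhere
\end{equation}
\end{proof}

\begin{prop}\label{prop:occ}
W.h.p.\ the following holds for all admissible families, all $i$, all $R\in\cD$ and all $\gamma=2^{-k}\in[N^{-1},1]$. Let $\cJ$ be a set of indices $j\notin\cC_i$ with $\delta_j\le R$ and $g_{ij}\ge\gamma$. Put
\[
S(I)=\frac1N\sum_{j\in\cJ}\tau_{ij}(R;I),\qquad \mathsf e=\frac{R+\delta_i}{N\gamma}.
\]
\begin{enumerate}[(i)]
\item For every interval $I\subset[0,T]$, $S(I)\le CR^3|I|+N^{o(1)}\mathsf e$.
\item If $g_{ij}\wedge1\le2\gamma$ on $\cJ$, then $S([0,T])\prec\gamma^3R^3+\mathsf e$.
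\item If $s\in\cD$ and $\delta_j>s$ on $\cJ$, then $S([0,T])\prec R^3/(Ns^2)+\mathsf e$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a grid of mesh at most $1/N$ in $[0,T]$ and an $\ell$-net of the unit ball, both of polynomial size. For an interval $J$ with endpoints in the grid and a point $\xi$ of the net, let
\[
\phi(z')=\min\Big\{\frac{QR}\gamma,\ \big|\{t\in J:|Y_i(t)+\xi-Y(t,z')|\le4R\}\big|\Big\}.
\]
Conditionally on $z_i$, \eqref{eq:dens} shows that $\phi$ has type $(R/\gamma,R^3|J|)$ and that $\int\phi f_0\le CR^3|J|$. By \eqref{eq:bern} and Proposition \ref{prop:sparse}, w.h.p., for all choices of the parameters,
\begin{gather*}
\sum_{j\ne i}\phi(z_j)\le CNR^3|J|+N^{o(1)}\frac R\gamma,\qquad
\sum_{j\ne i:\,g_{ij}\le2\gamma}\phi(z_j)\prec N\gamma^3R^3|J|+\frac R\gamma,\\
\sum_{j\ne i:\,\delta_j>s}\phi(z_j)\prec\frac{R^3|J|}{s^2}+\frac R\gamma .
\end{gather*}

Now take an admissible family. Cover $I$ by at most $C(1+\delta_i/R)$ grid intervals $J$, each of length at most $R/\delta_i$, with total length at most $|I|+2/N$. On each $J$ there is a net point $\xi$ with $|\xi_i-\xi|\le2R$. For $j\in\cJ$ we have $|\xi_j|\le R$, and Lemma \ref{lem:pass} gives $\tau_{ij}(R)\le QR/\gamma$. Hence $\tau_{ij}(R;J)\le\phi(z_j)$. Summing over $j$ and $J$ proves the three claims. (For $\gamma\ge1/2$, (ii) follows from (i).)
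\end{proof}

\section{The Mean-Field Limit}\label{sec:mfl}

For an admissible family, write $\Phi^X=\Phi_r[\mu_X]$. We split the difference between the forces as
\begin{equation}\label{eq:split}
-\nabla\Phi^X(X_i)-E^f(Y_i)=F_i^{\rm cl}+F_i^{\rm fl}+F_i^{\rm st}+F_i^{\rm el},
\end{equation}
where the cluster, fluctuation, stability and electron terms are
\begin{align*}
F_i^{\rm cl}&=\frac1N\sum_{j\in\cC_i}K_r(X_i-X_j),&
F_i^{\rm fl}&=\frac1N\sum_{j\notin\cC_i}K_r(Y_i-Y_j)-K_r*\rho(Y_i),\\
F_i^{\rm st}&=\frac1N\sum_{j\notin\cC_i}\big[K_r(X_i-X_j)-K_r(Y_i-Y_j)\big],&
F_i^{\rm el}&=K*e^{\Phi^f}(Y_i)-K*e^{\Phi^X}(X_i).
\end{align*}
We measure the displacements by the non-decreasing function
\[
u(t)=\max_i\sup_{t'\le t}\frac{|\xi_i(t')|}{\omega_i}\le1 .
\]

\subsection{Estimates for the Forces}

\begin{prop}\label{prop:fl}
W.h.p., for all $i$,
\[
\sup_{t\le T}\Big|\int_0^tF_i^{\rm fl}\Big|\prec N^{-\e}\delta_i\qquad\text{and}\qquad\int_0^T|F_i^{\rm fl}|\prec N^{-\e}\kappa .
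\]
\end{prop}

\begin{proof}
Condition on $z_i$, and let
\[
P(z')=\frac1N\int_0^T\big(|Y_i-Y(t,z')|+\ell\big)^{-2}\dd t .
\]
Let $\tau(a)$ be the time that $Y(\cdot,z')$ spends within distance $a$ of $Y_i$. We sort $z'$ according to the dyadic size $\gamma\le1$ of $|z'-z_i|\wedge1$. By Lemma \ref{lem:pass} and \eqref{eq:dens},
\[
\EE\tau(a)^2\prec\sum_\gamma\frac a\gamma\,\gamma^3a^3\prec a^4 .
\]
By \eqref{eq:dyadic}, $\EE P^2\prec N^{-2}$. Call $j$ \emph{strong} if $P(z_j)>N^{-1/2}$. This has probability $\prec1/N$, so w.h.p.\ the number of strong $j$ is $\prec1$. Moreover, $N\EE[P\one_{P>N^{-1/2}}]\le N^{3/2}\EE P^2\prec N^{-1/2}$. Define
\[
\Xi(t)=\frac1N\sum_{j\ne i}\Big(K_r(Y_i-Y_j)\one_{j\text{ not strong}}-\EE\big[K_r(Y_i-Y_j)\one_{j\text{ not strong}}\big]\Big).
\]
Then
\[
\int_0^T|F_i^{\rm fl}-\Xi|\prec N^{-\e}\delta_i .
\]
Indeed, each strong $j\notin\cC_i$ is covered by \eqref{eq:single}. Each of the at most $M$ indices of $\cC_i$ that are not strong contributes at most $CN^{-1/2}$. The expectations differ by $\prec N^{-1/2}$.

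By \eqref{eq:bern}, $|\int_0^t\Xi|\prec N^{-1/2}$ w.h.p.\ for $t$ in a grid of mesh $N^{-2}$. This extends to all $t$ because $|\Xi|\le CN$, and the first claim follows.

For the second claim, split $K_r$ at the radius $N^{-1/3}$. The inner part has $L^1$ norm at most $CN^{-1/3}$. By the second bound in \eqref{eq:bern}, with $B=CN^{-1/2}$, it contributes $\prec N^{-1/3}$ to $\int_0^T|\Xi|$. The outer part has squared $L^2$ norm at most $CN^{1/3}$ and is bounded by $CN^{2/3}$. By the first bound in \eqref{eq:bern}, it contributes $\prec N^{-1/3}$ to $|\Xi(t)|$ outside the exceptional times, and these times are negligible. Finally, $N^{-1/3}\le N^{-\e}\kappa$.
\end{proof}

\begin{prop}\label{prop:st}
W.h.p., for all admissible families and all $i$ and $t$,
\[
\int_0^t|F_i^{\rm st}|\le C\omega_i\log N\int_0^tu+N^{-\e+o(1)}\delta_i .
\]
\end{prop}

\begin{proof}
By \eqref{eq:kernel},
\begin{equation}\label{eq:Kdiff}
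|K_r(x)-K_r(y)|\le C\sum_{a\in\cD}a^{-3}\min\{a,|x-y|\}\big(\one_{|x|\le a}+\one_{|y|\le a}\big).
\end{equation}
To see this, consider the least $a\in\cD$ with $a\ge\min\{|x|,|y|\}$. Use the mean value theorem if $|x-y|\le a/4$, and bound the two terms separately otherwise.

Both $(X_i)$ and $(Y_i)$ are admissible, and $|\cD|\le C\log N$. It therefore suffices to prove, for each $a\in\cD$ and any admissible family $(X_i')$, that
\begin{equation}\label{eq:goal}
\frac1{Na^3}\sum_{j\notin\cC_i}\int_0^t\min\{a,(\omega_i+\omega_j)u\}\,\one_{|X_i'-X_j'|\le a}\le C\omega_i\int_0^tu+N^{-\e+o(1)}\delta_i .
\end{equation}
Below, $\tau_{ij}$ refers to $(X_i')$. Let $\gamma_1$ be the power of $2$ in $(N^{-\e/2}/2,N^{-\e/2}]$, so that
\begin{equation}\label{eq:g1}
\frac1{Na^2\gamma_1}\le2N^{-\e}.
\end{equation}

\emph{Step 1: indices with $\delta_j=\ell$ and $g_{ij}\ge\gamma_1$.}
Here $\omega_j=\ell\le\omega_i$, so the weight in \eqref{eq:goal} is at most $\min\{a,2\omega_iu\}$. This function is non-decreasing in time, so its superlevel sets are intervals. We apply Proposition \ref{prop:occ}(i) with $R=a$ to each of them and integrate over the levels. The contribution to \eqref{eq:goal} is at most
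\[
C\omega_i\int_0^tu+N^{o(1)}\,\frac{\min\{a,\delta_i\}(a+\delta_i)}{Na^3\gamma_1}.
\]
Since $\min\{a,\delta_i\}(a+\delta_i)\le2a\delta_i$, the last term is $\prec N^{-\e}\delta_i$ by \eqref{eq:g1}.

\emph{Step 2: the other indices.}
We divide these into $O(\log^2N)$ classes by the conditions
\[
\gamma\le g_{ij}\wedge1<2\gamma,\qquad s<\delta_j\le2s .
\]
Here $\gamma$ is a power of $2$ with $\kappa\prec\gamma\le1$. Either $s\in\cD$, or else $s=\ell/2$ and $\gamma<\gamma_1$. Put $p=\min\{\gamma^3,1/(Ns^2)\}$ in the first case and $p=\gamma^3$ in the second.

Fix a class containing some $j$ with $\tau_{ij}(a)>0$. Let $R$ be the least element of $\cD$ with
\[
R\ge\max\big\{a,\ 2s,\ \min\{\delta_i,a\gamma_1/\gamma\}\big\}.
\]
Either $R=a$, or $R\le4\kappa\prec\gamma$. In both cases $\tau_{ij}(a)\prec(a/R)\tau_{ij}(R)$, by Lemma \ref{lem:pass}. By Proposition \ref{prop:occ}(ii) and (iii), the contribution of the class to \eqref{eq:goal} is $\prec T_1+T_2$, where
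\[
T_1=\frac{R^2p}{a^2}\min\{a,\delta_i+2s\},\qquad T_2=\frac1{N\gamma a}\Big(1+\frac{\delta_i}R\Big).
\]
If $R\ge\delta_i$, then $T_2\prec N^{-\e}\delta_i$ by \eqref{eq:key}. Otherwise $R\ge a\gamma_1/\gamma$, and the same bound follows from \eqref{eq:g1}. For $T_1$ there are three cases. We use that $1/(N\ell)\le N^{-2\e}\delta_i$.
\begin{itemize}
\item If $R=a$, then $T_1\le(\delta_i+2s)p$. This is at most $3N^{-2\e}\delta_i$ when $s\in\cD$, and at most $2\gamma_1^3\delta_i$ when $s=\ell/2$.
\item If $R=2s>a$, then $s\in\cD$ and $T_1\le4s^2p/a\le4/(N\ell)$.
\item Otherwise $a\le R/2<\min\{\delta_i,a\gamma_1/\gamma\}$. Then $\gamma<\gamma_1$ and $R^2\le4\delta_ia\gamma_1/\gamma$. Hence $T_1\le R^2\gamma^3/a\le4\gamma_1^3\delta_i$.
\end{itemize}
In every case $T_1\le CN^{-\e}\delta_i$, which proves \eqref{eq:goal}.
\end{proof}

\begin{prop}\label{prop:el}
W.h.p., for all admissible families and all $i$ and $t$,
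\[
\int_0^t|F_i^{\rm el}|\le C\omega_i\int_0^tu+N^{-\e+o(1)}\ell .
\]
\end{prop}

\begin{proof}
For $s\in\cD$ let $\phi_s(y)=\ell^{-1}\one_{|y|\le4s}+s|y|^{-2}\one_{|y|>4s}$. Then $\phi_s\le1/\ell$ and $\|\phi_s\|_1\le Cs^2/\ell$. Note also that $\|G_r\|_2\le C$ and $\|G_r\|_\infty\le C/\ell$. By \eqref{eq:bern} and Proposition \ref{prop:sparse}, w.h.p.\ the following hold outside the exceptional times, for all $s\in\cD$ and all $x$ in a spatial grid of mesh $N^{-2}$:
\[
|G_r*(\mu_Y-\rho)(x)|\prec N^{-1/2},\qquad
\frac1N\sum_j(|x-Y_j|+\ell)^{-2}\le C,\qquad
\frac1N\sum_{j:\,\delta_j>s}\phi_s(x-Y_j)\prec\frac1{N\ell}.
\]
By \eqref{eq:kernel}, $|G_r(x-X_j)-G_r(x-Y_j)|$ is at most $Cu\ell(|x-Y_j|+\ell)^{-2}$ if $\delta_j=\ell$. It is at most $C\phi_s(x-Y_j)$ if $s<\delta_j\le2s$. Since $G_r$ is $CN$-Lipschitz, we deduce that
\[
\|G_r*(\mu_X-\rho)\|_\infty\le Cu\ell+N^{-1/2+o(1)}\le1 .
\]
By Lemma \ref{lem:pb} and $e^{\Phi^f}\le D$, the quantity $\|e^{\Phi^X}-e^{\Phi^f}\|_\infty$ is also at most $Cu\ell+N^{-1/2+o(1)}$. Since $K\in L^1$ and $K*e^{\Phi^f}$ is $C$-Lipschitz, we get $|F_i^{\rm el}|\le C\omega_iu+N^{-1/2+o(1)}$.

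At the exceptional times, Lemma \ref{lem:pb} gives $|F_i^{\rm el}|\le Cr^{-3}\le CN^{3/2}$. Their contribution is therefore negligible.
\end{proof}

\subsection{Dynamical Estimate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $N$ is large. We work on the event where \eqref{eq:mean}, Lemma \ref{lem:clusters} and Propositions \ref{prop:fl}--\ref{prop:el} hold. Let $(X_i,V_i)$ solve \eqref{eq:particles}, define $u$ as above, and put
\[
w(t)=\max_i\sup_{t'\le t}\frac{|V_i-W_i|(t')}{\omega_i}.
\]
Let $t_*\le T$ be the largest time up to which $u,w\le1$. Keeping $\xi_i=X_i-Y_i$ constant after $t_*$ produces an admissible family. Since $\delta_i\prec\omega_i$, for $t\le t_*$ we have
\begin{equation}\label{eq:ext}
\int_0^t\big(|F_i^{\rm st}|+|F_i^{\rm el}|\big)\le\omega_i\Big(C\log N\int_0^tu+N^{-\e/2}\Big).
\end{equation}

\emph{Single particles.}
If $\cC_i=\{i\}$, then $F_i^{\rm cl}=0$. By \eqref{eq:split}, \eqref{eq:ext} and the first bound of Proposition \ref{prop:fl},
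\[
|V_i-W_i|(t)\le\omega_i\Big(C\log N\int_0^tu+2N^{-\e/2}\Big).
\]

\emph{Clusters.}
Let $\cC$ be a cluster with at least two elements, and let $\omega$ be the common value of $\omega_i$ on $\cC$. Fix $k\in\cC$, and put $U_i=V_i-W_k$ for $i\in\cC$. Then $\dot U_i=F_i^{\rm cl}+F_i$, where
\[
F_i=F_i^{\rm fl}+F_i^{\rm st}+F_i^{\rm el}+E^f(Y_i)-E^f(Y_k).
\]
By \eqref{eq:bilip} and Lemma \ref{lem:clusters}(iii),
\[
|U_i(0)|\le\omega/Q,\qquad|W_i-W_k|\le L\omega/Q,\qquad|E^f(Y_i)-E^f(Y_k)|\le L^2\omega/Q .
\]
Since $\kappa\prec\omega$, \eqref{eq:ext} and the second bound of Proposition \ref{prop:fl} give
\[
\int_0^t|F_i|\le C\omega\Big(\log N\int_0^tu+\frac{L^2}Q\Big).
\]
As $G_r$ is even and $U_i-U_j=V_i-V_j$, we have the energy identity
\[
\frac{\mathrm d}{\mathrm dt}\Big(\frac12\sum_{i\in\cC}|U_i|^2+\frac1{2N}\sum_{i\ne j\in\cC}G_r(X_i-X_j)\Big)=\sum_{i\in\cC}U_i\cdot F_i .
\]
The potential energy is bounded in absolute value by $CM^2/(N\ell)=CM^2N^{-\e}\kappa^2\le\omega^2/Q^2$. Thus $\bar U=\max_{i\in\cC}\sup_{[0,t]}|U_i|$ satisfies
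\[
\bar U^2\le\frac{CM\omega^2}{Q^2}+2\bar U\sum_{i\in\cC}\int_0^t|F_i| .
\]
It follows that $|V_i-W_i|(t)\le CM\omega\big(\log N\int_0^tu+L^2/Q\big)$ for $i\in\cC$.

\emph{Conclusion.}
Put $\Omega^2=CM\log N$. For $t\le t_*$ we have shown that
\[
w(t)\le\Omega^2\int_0^tu+Q^{-1/2},\qquad u(t)\le\int_0^tw .
\]
By Gr\"onwall's lemma, $\Omega u+w\le Q^{-1/2}e^{\Omega T}$. The right side tends to zero, because $\Omega=o\big((\log N)^{2/3}\big)$. Hence $u+w\le1/2$ on $[0,t_*]$, and $t_*=T$ by continuity. We conclude that $\Delta_i\le\delta_i/2$ for every $i$. The theorem now follows from $\delta_i\le\kappa$ and \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
The term $F_i^{\rm el}$ is absent. Elsewhere we used only that $G_r$ is even and satisfies \eqref{eq:kernel}. This proves the result on $\TT^3$.

On $\R^3$, Lemma \ref{lem:flow} still holds, since $\rho\in L^1\cap L^\infty$. The only change is that the scales in $\cD$ do not cover distances greater than one. We must therefore add $C$ to the right side of \eqref{eq:dyadic}, and $C|x-y|$ to the right side of \eqref{eq:Kdiff}. The first addition changes \eqref{eq:single} and $P$ by $O(1/N)$. By \eqref{eq:mean}, the second adds at most $Cu(\omega_i+2\ell)\le3Cu\omega_i$ to $|F_i^{\rm st}|$. All the estimates are unaffected.
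\end{proof}

\section{Complete Screening of Small Ions}\label{sec:fail}

When $Nr\ll1$, the Debye length inside an ion is of order $r\sqrt{Nr}$, much smaller than the ion itself. The next lemma shows that the electrons then shield the centre of the ion from all other charges.

\begin{lemma}\label{lem:cage}
There is $c_0>0$, depending only on $\chi$, with the following property. Suppose that $Nr\log^2(1/r)\le c_0$, and that $|X_i-X_j|\ge2r$ for all $j\ne i$. Then $|\nabla\Phi_r[\mu_X](X_i)|\le r^2$.
\end{lemma}

\begin{proof}
Translate so that $X_i=0$, and write $\Phi=\Phi_r[\mu_X]$. For small $c_0$, the radius $r$ is small and $r\le1/N$. We use the comparison principle for $-\Delta\Phi+e^\Phi$. As for Lemma \ref{lem:pb}, it follows by considering an interior maximum of the difference of the two functions.

\emph{Step 1: $|\Phi|\le C\log(1/r)$.}
Lemma \ref{lem:pb} gives $e^\Phi\le Cr^{-3}$. By \eqref{eq:kernel}, $r|G_r|\le C_1$ for some constant $C_1$. The function $\underline\Phi=rG_r-C_1+\log r$ satisfies
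\[
-\Delta\underline\Phi+e^{\underline\Phi}\le r(\chi_r-1)+r\le\chi_r*\mu_X .
\]
Hence $\Phi\ge\underline\Phi\ge\log r-2C_1$.

\emph{Step 2: a shell of electrons.}
Since $\chi$ is radial, there are $\sigma,a,c_1>0$ with $2a<\sigma<1-2a$ such that $\chi\ge c_1$ on $\{||x|-\sigma|\le2a\}$. Put
\[
n=\frac{c_1}{Nr^3},\qquad\Sigma=\{x:||x|-\sigma r|\le ar\}.
\]
Let $x_0\in\Sigma$. On the ball $B(x_0,ar)$ we have $\chi_r*\mu_X\ge n$. Hence $\log(n/2)-n|x-x_0|^2/12$ is a subsolution there. On the boundary of the ball it is at most $C\log(1/r)-c/(Nr)$. By Step 1, this is less than $\Phi$ if $c_0$ is small. Therefore $e^\Phi\ge n/2$ on $\Sigma$.

\emph{Step 3: reflection.}
No other ion meets the open ball $B(0,r)$, so $\chi_r*\mu_X$ is even there. On this ball, $\psi(x)=\Phi(x)-\Phi(-x)$ thus solves
\[
\Delta\psi=q\psi,\qquad q(x)=\int_0^1e^{\theta\Phi(x)+(1-\theta)\Phi(-x)}\dd\theta .
\]
Here $0\le q\le Cr^{-3}$, and $q\ge n/2$ on $\Sigma$. Let $|x_0|=\sigma r$ and $\nu=\sqrt{n/2}$. On $B(x_0,ar)\subset\Sigma$, the function $\sum_{m=1}^3\cosh(\nu(x-x_0)_m)$ is a supersolution for $-\Delta+q$. It equals $3$ at $x_0$, and is at least $\cosh(\nu ar/\sqrt3)$ on the boundary. Hence, if $c_0$ is small,
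\[
|\psi(x_0)|\le C\log(1/r)\exp\big(-c/\sqrt{Nr}\big)\le r^5 .
\]
By the maximum principle, $|\psi|\le r^5$ on $B(0,\sigma r)$. The interior gradient estimate for Poisson's equation now gives
\[
2|\nabla\Phi(0)|=|\nabla\psi(0)|\le C\big(r^{-1}\cdot r^5+r\cdot r^{-3}\cdot r^5\big)\le r^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
For fixed $x,v,v'$, the set of $x'$ with $\min_{t\le T}|x-x'+t(v-v')|\le3r$ has measure at most $Cr^2(1+|v-v'|)$. By symmetry we may restrict to $|v'|\le|v|$. By \eqref{eq:f0}, the probability that two given free trajectories come within distance $3r$ is therefore at most
\[
Cr^2\iint(1+|v|)f_0(x,v)\dd x\dd v\int\frac{\dd v'}{1+|v'|^k}\le Cr^2 .
\]
So, with probability at least $1-CN^2r^2$, no two free trajectories come within distance $3r$.

We work on this event. As long as the ions remain $2r$ apart, Lemma \ref{lem:cage} gives $|\dot V_i|\le r^2$ for all $i$. Hence $|V_i-v_i|\le Tr^2$ and $|X_i-x_i-tv_i|\le T^2r^2<r/4$. These bounds keep the ions more than $5r/2$ apart, so by continuity they hold up to time $T$.
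\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), apply Theorem \ref{thm:main} with $\e=\min\{1/12,1/2-\beta\}$. Then use the convergence of the flows quoted after \eqref{eq:f0}, and the law of large numbers. Part (ii) follows in the same way from Theorem \ref{thm:fail}.

Suppose now that $\tilde f=f_0(x-tv,v)$ solves \eqref{eq:vpme} on $[0,T]$, with potential $\Phi$. Then $\nabla\Phi\cdot\nabla_v\tilde f=0$ in the sense of distributions. Testing against truncations of $v$ gives $\rho_{\tilde f}\nabla\Phi=0$ almost everywhere.

The density $\rho_{\tilde f}$ is bounded, so $\Phi(t)\in W^{2,2}$. Consequently, for almost every $t$, $\Delta\Phi=0$ almost everywhere on $\{\rho_{\tilde f}>0\}$. On the complement, $\Delta\Phi=e^\Phi>0$. Thus $\Phi(t)$ is subharmonic on the torus, and hence constant. This forces $\rho_{\tilde f}(t)\equiv1$ for almost every $t$. Letting $t\to0$ gives $\rho_{f_0}\equiv1$.
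\end{proof}

\end{document}
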